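\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{\bf AN ISOPERIMETRIC FORM OF THE GOLOD--SHAFAREVICH INEQUALITY
FOR GROUPS AND ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\noindent{\em Proof}.}{\hfill$\Box$\medskip}
\newcommand{\GA}{G^{\alpha}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\TT}{{\mathcal T}}

\begin{document}
\maketitle

\section{Introduction}
Let $G$ be an infinite group with a presentation
$\GA=\langle X\mid R\rangle$, $X=\{x_1,\ldots,x_n\}$. The normalized
cyclomatic quotient $\hat\Xi(\GA)$ of Rosenmann \cite{Ros} is $1-n$ plus the
supremum, over the finite subgraphs of the Cayley graph, of the number of
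independent circuits per vertex. Equivalently,
\begin{equation}
\hat\Xi(\GA)=-\inf_{A}\frac{1}{|A|}\sum_{i=1}^{n}|Ax_i\setminus A|,
\qquad A\subseteq G \mbox{ finite and non-empty}.
\label{eqXi}
\end{equation}
So $-2\hat\Xi(\GA)$ is the edge isoperimetric constant, and it is positive
exactly when $G$ is non-amenable. It is observed in \cite{Ros} that in several
cases $\hat\Xi(\GA)$ coincides with the Euler characteristic. We show that it
is always bounded by a graded Euler characteristic. Fix a field $k$,
substitute $x_i=1+u_i$ in a relator $r$, and let $\deg r$ be the lowest degree
occurring in the non-commutative power series $r-1$. Put
$\chi(t)=1-nt+\sum_{r\in R}t^{\deg r}$. Then (Theorem~\ref{thGroup})
\begin{equation}
\hat\Xi(\GA)\leq\frac{\chi(t)}{t}\qquad\mbox{for all } 0<t<1,
\label{eqMain}
\end{equation}
and the same bound holds for every other finite generating set of $G$. In
terms of the Betti numbers $b_i=\dim H_i(G;k)$, with $1\leq b_2<\infty$, this
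gives
\begin{equation}
\hat\Xi(\GA)\ \leq\ 2\sqrt{b_2}-b_1\ \leq\ 1-b_1+b_2 .
\label{eqBetti}
\end{equation}
The coefficient $2$ in (\ref{eqBetti}) is optimal, and (\ref{eqMain}) is
asymptotically attained near each of the points $t=1,1/2,\ldots,1/(n-1)$.

The theorem of Golod and Shafarevich \cite{GS}, in the form due to Vinberg
\cite{Vin}, says that $\chi(t)\geq 0$ when $G$ is finite. Inequality
(\ref{eqMain}) extends it from finite groups to finite subgraphs of arbitrary
Cayley graphs. The limiting case $t=1$ follows from the inequality of Lyons,
Pichot and Vassout \cite{LPV} between the isoperimetric constant and the first
$\ell^2$-Betti number. For $t<1$ and $k={\mathbb F}_p$ the known results are
qualitative. Ershov \cite{Er1} proved that a group with $\chi(t)<0$ is
non-amenable by producing an infinite quotient with property (T), and in an
appendix to that paper Jaikin-Zapirain proved uniform non-amenability. An
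approach through graded algebras had been proposed by Bartholdi \cite{Bar2},
but the later survey \cite[Problem~9]{Er2} lists a direct proof, avoiding
property (T), as an open problem. The proof of (\ref{eqMain}) solves this
problem.

We deduce (\ref{eqMain}) from a theorem on algebras over an arbitrary field,
which is the main result of the paper (Theorem~\ref{thAlg}). Every complete
augmented algebra with generators $u_1,\ldots,u_n$ and series $\chi(t)$ has a
non-zero quotient in which all finite-dimensional subspaces $V$ satisfy
\begin{equation}
\dim\,(V+Vu_1+\cdots+Vu_n)/V\ \geq\ -\frac{\chi(t)}{t}\,\dim V .
\label{eqLinear}
\end{equation}
In particular, every Golod--Shafarevich algebra has a non-amenable quotient.
The proof is a dimension count on a variety of finite-dimensional modules.
The theorem also applies to groups which are not given by a presentation with
$\chi(t)<0$, such as the torsion groups that Golod \cite{Go1} found inside nil
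algebras. It yields non-amenable nil algebras and non-amenable Lie algebras
without free subalgebras of rank $2$, so the analogue of von Neumann's problem
has a negative answer in both categories (Theorem~\ref{thNil}). In the last
section the exact constant is used to answer a question of Ershov, Golan and
Sapir \cite{EGS}: a direct product may have a smaller Tarski number than each
of its factors.

\medskip
The following notation is fixed throughout. We allow the generators to have
different degrees, so that generalized Golod--Shafarevich presentations are
included. Let $d_1,\ldots,d_n$ be positive integers, and let
$P=k\langle\langle u_1,\ldots,u_n\rangle\rangle$ with $\deg u_i=d_i$. The
degree of a series is the least degree of its monomials, $\deg 0=\infty$, and
$P^j$ is the ideal of series of degree at least $j$. Let $\RR$ be a family of
elements of $P^1$ and let $\Lambda$ be the quotient of $P$ by the closed ideal
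generated by $\RR$. For a fixed $t$ with $0<t<1$ we write
\[
\omega=\sum_{i=1}^{n}t^{d_i},\qquad h=\sum_{\rho\in\RR}t^{\deg\rho},\qquad
\chi(t)=1-\omega+h,
\]
and we assume that $h<\infty$. A {\em module} is a vector space on which
$u_1,\ldots,u_n$ act linearly from the right. A representation of a group
generated by $x_1,\ldots,x_n$ is regarded as a module by $u_i=x_i-1$. Finally,
$X_d=\{x_i\mid d_i=d\}$.

\section{The Boundary of a Subspace}
We begin with linear versions of the number of inner edges and of the size of
the boundary of a subgraph.

\begin{definition}
{\em
For a finite-dimensional subspace $V$ of a module, let $E_d(V)$ be the space
of tuples $(v_i)$ of elements of $V$, indexed by the $i$ with $d_i=d$, such
that $\sum_i v_iu_i\in V$. Put
\[
e(V)=\sum_d t^d\dim E_d(V),\qquad
\partial(V)=\sum_d t^d\dim\Big(\big(V+\sum_{i:\,d_i=d}Vu_i\big)\big/V\Big).
\]
The module is {\em $c$-sparse} if $e(V)\leq c\dim V$ for all such $V$.
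}
\end{definition}
By the rank-nullity theorem,
\begin{equation}
e(V)+\partial(V)=\omega\dim V .
\label{eqSum}
\end{equation}
Thus a non-zero module which is $c$-sparse for some $c<\omega$ has no almost
invariant finite-dimensional subspaces, that is, it is non-amenable in the
sense of \cite{Bar1}.

\begin{lemma}
Let $\pi$ be a homomorphism of modules, $V$ a finite-dimensional subspace of
its domain, and $V'=V\cap\ker\pi$. Then
\[
e(V)\leq e(\pi V)+e(V'),\qquad \partial(V)\geq\partial(\pi V)+\partial(V').
\]
In particular, an extension of $c$-sparse modules is $c$-sparse.
\label{lmHom}
\end{lemma}
\begin{proof}
The map $E_d(V)\to E_d(\pi V)$ induced by $\pi$ has kernel $E_d(V')$. This
gives the first inequality, and the second follows by (\ref{eqSum}).
\end{proof}

The next theorem shows that any one non-zero representation of a group gives a
bound for its Cayley graph. Two ideas in the proof are borrowed. The function
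$f_W$ is Bartholdi's Steiner point of a subspace \cite{Bar1}. The passage to a
set of extremal ratio appears in \cite[Lemma~2.2]{Ros}, and is used in a
similar way by Petridis \cite{Pet} and in \cite[Section~3]{EGS}.

\begin{theorem}
Let $G$ be generated by $x_1,\ldots,x_n$, let $M$ be a $c$-sparse
representation of $G$, and let $H$ be a subgroup which fixes a non-zero vector
$m\in M$. Then every finite set $A$ of right cosets of $H$ satisfies
\[
\sum_d t^d\,|AX_d\setminus A|\geq(\omega-c)\,|A| .
\]
\label{thTransfer}
\end{theorem}
\begin{proof}
Let $\Omega=H\backslash G$. The left-hand side is $\partial(kA)$, computed in
the permutation module $k\Omega$. We may assume that $A$ is non-empty and that
no non-empty subset of $A$ has a smaller ratio than
$\theta=\partial(kA)/|A|$. We must show that $\theta\geq\omega-c$.

Let $W$ be a finite-dimensional subspace of $k\Omega$. Take a finite set $B$
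with $W\subseteq kB$ and order it uniformly at random. The leading point of a
non-zero vector is the largest point of its support. For every order the
vectors of $W$ have exactly $\dim W$ distinct leading points. Let $f_W(a)$ be
the probability that $a$ is one of them. This does not depend on $B$, and
\[
\sum_a f_W(a)=\dim W,\qquad f_{Wg}(ag)=f_W(a),\qquad
f_W\leq f_{W'}\ \mbox{ if } W\subseteq W'.
\]
Now let $W\subseteq kA$, and put $A_s=\{a\mid f_W(a)>s\}\subseteq A$ for
$0\leq s\leq1$. The function attached to $W+\sum_{x\in X_d}Wx$ exceeds $s$ on
$A_s\cup A_sX_d$. So this space has dimension at least
$\int_0^1|A_s\cup A_sX_d|\,ds$, whereas $\dim W=\int_0^1|A_s|\,ds$. Therefore
\begin{equation}
\partial(W)\geq\int_0^1\partial(kA_s)\,ds\geq\theta\int_0^1|A_s|\,ds
=\theta\dim W .
\label{eqSub}
\end{equation}

Let $\pi:k\Omega\to M$ be the homomorphism $Hg\mapsto mg$, and let
$V=\pi(kA)$, a non-zero space. Lemma~\ref{lmHom} and (\ref{eqSub}), applied to
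$W=kA\cap\ker\pi$, give
\[
(\omega-c)\dim V\leq\partial(V)\leq\theta|A|-\theta\dim W=\theta\dim V ,
\]
as required.
\end{proof}

In particular, every non-zero representation of a finitely generated amenable
group, over any field, is an amenable module.

\section{Generic Modules}
We now construct a non-zero $(1+h)$-sparse $\Lambda$-module. When $\chi(t)<0$
such a module must be infinite-dimensional. It will be approximated by
finite-dimensional modules which satisfy a weighted form of the inequality up
to a small error. The counting of parameters is of the kind used for general
representations of quivers (see \cite{Sch}). What allows us to keep the
relations is that the modules are built from the bottom up, with dimensions
growing by the factor $1/t$ at each step.

Let $\bar k$ be the algebraic closure of $k$. For a $\bar k$-space, $\dim$ and
$e$ are computed over $\bar k$. We write
\[
g(W)=e(W)-(1+h)\dim W .
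\]

\begin{lemma}
For every $L\geq1$ there are a finite-dimensional $\bar k$-space $M$, on which
$\Lambda$ acts $\bar k$-linearly, and subspaces
$M=M^0\supseteq M^1\supseteq\cdots$ with
\[
M^0\neq M^1,\qquad M^L=0,\qquad M^jP^a\subseteq M^{j+a},
\]
such that the following holds. Let $1\leq l\leq L$, let $W$ be a subspace of
$M/M^l$ of dimension at most $L$, and put $W^j=W\cap(M^j/M^l)$. Then
\begin{equation}
S(W):=\sum_{j=0}^{l-1}t^j\big(g(W^j)-g(W^{j+1})\big)\leq 2nt^l\dim W .
\label{eqGeneric}
\end{equation}
\label{lmGeneric}
\end{lemma}
\begin{proof}
Let $N$ be an integer with $Nt^L>n(n+2)L^2$. Take a chain of spaces with
$\dim M^j=\lfloor Nt^j\rfloor$ for $j<L$ and $M^j=0$ for $j\geq L$, and choose
complements $M^j=C_j\oplus M^{j+1}$. For all $j\geq0$ and $l\leq L$,
\begin{equation}
\dim M^j\leq Nt^j,\qquad \dim\,(M^j+M^l)/M^l\geq Nt^j-Nt^l-1 .
\label{eqDim}
\end{equation}

By downward induction on $j$ we construct an irreducible variety $\PP_j$ of
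$\Lambda$-module structures on $M^j$ which satisfy
$M^au_i\subseteq M^{a+d_i}$ for $a\geq j$. The variety $\PP_L$ is a point.
Write each $\rho\in\RR$ as $\sum_i u_i\rho_i$. A point of $\PP_{j+1}$
determines the space
\[
Z_j=\Big\{(z_1,\ldots,z_n)\in\bigoplus_{i=1}^n M^{j+d_i}\ \Big|\
\sum_i z_i\rho_i=0\mbox{ for all }\rho\in\RR\Big\}.
\]
Since $\sum_i z_i\rho_i$ always lies in $M^{j+\deg\rho}$, we get from
(\ref{eqDim}) that
\begin{equation}
\mbox{$Z_j$ has codimension at most $hNt^j$ in $\bigoplus_i M^{j+d_i}$.}
\label{eqZ}
\end{equation}
Any linear map $C_j\to Z_j$, read as $m\mapsto(mu_1,\ldots,mu_n)$, extends the
action from $M^{j+1}$ to $M^j$. Each $\rho\in\RR$ then annihilates both $C_j$
and $M^{j+1}$, and $P^L$ acts as zero, so $M^j$ is a $\Lambda$-module. Over a
dense open subset of $\PP_{j+1}$ the spaces $Z_j$ have constant dimension and
form a vector bundle. We let $\PP_j$ be the total space of the bundle
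${\rm Hom}(C_j,Z_j)$ over this subset.

We claim that a general point of $\PP_0$ satisfies (\ref{eqGeneric}). For a
subspace $W\subseteq M/M^l$ put
\[
w=\dim W,\qquad w_j=\dim W^j/W^{j+1},\qquad
e_{j,d}=\dim E_d(W^j)/E_d(W^{j+1}).
\]
We call these numbers, together with $l$, the type of $W$. We have
$\sum_{j,d}e_{j,d}\leq nw$, so there are finitely many types with $w\leq L$.
Also
\[
S(W)=\sum_{j<l}t^j\Big(\sum_d t^de_{j,d}-(1+h)w_j\Big)
\]
depends only on the type. Fix a type with $S=S(W)>2nt^lw$, so that $w\geq1$.
It suffices to show that the points of $\PP_0$ which admit a subspace of this
type lie in a proper closed subset.

Suppose that $W$ is such a subspace. Lift a basis of $W$, adapted to the chain
$(W^j)$, to vectors $v_1,\ldots,v_w\in M$. For each $j$, exactly $w_j$ of them
are {\em of level $j$}: these lie in $M^j$ and are independent modulo
$M^{j+1}$. For each $j$ and $d$, a basis of $E_d(W^j)$ modulo $E_d(W^{j+1})$
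gives $e_{j,d}$ congruences {\em of level $j$},
\begin{equation}
\sum_{i:\,d_i=d}\ \sum_a c_{ia}v_au_i\equiv\sum_a c_av_a\pmod{M^l},
\qquad c_{ia},c_a\in\bar k,
\label{eqCong}
\end{equation}
which involve only vectors of level at least $j$. Since $M^{j+1}$ is a
submodule, a tuple in $E_d(W^j)$ with all its entries in $W^{j+1}$ belongs to
$E_d(W^{j+1})$. Hence the $e_{j,d}$ arrays $(c_{ia})$ remain linearly
independent when $a$ is restricted to the vectors of level exactly $j$.

The choices of vectors $v_a$ and of coefficients $c_{ia},c_a$ having these
independence properties form a variety $\QQ$ which does not depend on the
module structure. By (\ref{eqDim}),
\begin{equation}
\dim\QQ\leq N\sum_{j<l}t^jw_j+n(n+1)w^2 .
\label{eqQ}
\end{equation}

Fix a point of $\QQ$, and regard the congruences (\ref{eqCong}) as conditions
on the module structure. Those of level $j$ depend only on the image of the
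structure in $\PP_j$. Fix also a point of $\PP_{j+1}$. For $v_a$ of level $j$,
let $m_a$ be its component in $C_j$ and let $z_{ia}=m_au_i$. The $m_a$ are
independent, so $(z_{ia})$ is the value of a surjective linear map
${\rm Hom}(C_j,Z_j)\to Z_j^{w_j}$. All other terms in a congruence of level
$j$ are already determined. The congruences of level $j$ therefore prescribe,
for each $d$, the classes modulo $M^l$ of $e_{j,d}$ independent linear
combinations of the vectors $z_{ia}\in M^{j+d}$ with $d_i=d$. In
$(\bigoplus_iM^{j+d_i})^{w_j}$ the set of solutions is empty or is an affine
subspace of codimension $\sum_de_{j,d}\dim\,(M^{j+d}+M^l)/M^l$. By
(\ref{eqDim}) and (\ref{eqZ}), the solutions in ${\rm Hom}(C_j,Z_j)$, if any,
have codimension at least
\[
\kappa_j=\sum_d e_{j,d}\,(Nt^{j+d}-Nt^l-1)-w_jhNt^j .
\]
Adding these codimensions along the tower $\PP_0\to\PP_1\to\cdots$, we find
that all the congruences together define a subset of $\PP_0$ of dimension at
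most $\dim\PP_0-\sum_j\kappa_j$.

So the closed subset of $\PP_0\times\QQ$ on which the congruences hold has
dimension at most $\dim\PP_0+\dim\QQ-\sum_j\kappa_j$. By (\ref{eqQ}),
\[
\sum_j\kappa_j-\dim\QQ\ \geq\ N(S-nwt^l)-nw-n(n+1)w^2
\ >\ Nt^L-n(n+2)L^2\ >\ 0 .
\]
Hence the projection of this subset to $\PP_0$ is not dense.
\end{proof}

\begin{theorem}
The algebra $\Lambda$ has a proper two-sided ideal $J$ such that $\Lambda/J$
is a $(1+h)$-sparse module. That is, every finite-dimensional subspace $V$ of
$\Lambda/J$ satisfies
\[
\partial(V)\geq-\chi(t)\dim V .
\]
\label{thAlg}
\end{theorem}
\begin{proof}
Let $M_L$, $L\geq1$, be the modules of Lemma~\ref{lmGeneric}, and put
\[
J=\{f\in\Lambda\mid\mbox{for every $q$, } M_Lf\subseteq M_L^q
\mbox{ for all sufficiently large } L\}.
\]
This is a two-sided ideal, and $1\notin J$ because $M_L\neq M_L^1$.

Suppose that $\Lambda/J$ is not $(1+h)$-sparse. By taking a violating subspace
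and passing to a subspace of it with the largest ratio, we obtain $V\neq0$
with
\begin{equation}
\gamma:=\frac{e(V)}{\dim V}>1+h,\qquad e(V')\leq\gamma\dim V'
\ \mbox{ for all } V'\subseteq V .
\label{eqStable}
\end{equation}
The space $\bar V=V\otimes\bar k$, in the module $(\Lambda/J)\otimes\bar k$,
also satisfies (\ref{eqStable}). Indeed, $e(\bar V)=e(V)$. By
Lemma~\ref{lmHom} and induction on $s$, every subspace of
$V^{\oplus s}\subseteq(\Lambda/J)^{\oplus s}$ has ratio at most $\gamma$. A
subspace of $\bar V$ comes from a subspace of $V\otimes k'$, where $k'/k$ has
some finite degree $s$. Viewed over $k$, the latter is a subspace of
$V^{\oplus s}$, and both $e$ and $\dim$ are multiplied by $s$.

Choose a linear lifting $\sigma:V\to\Lambda$. The elements
\begin{equation}
\sum_i\sigma(v_i)u_i-\sigma\Big(\sum_iv_iu_i\Big),\qquad (v_i)\in E_d(V),
\quad d\geq1,
\label{eqDefect}
\end{equation}
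span a finite-dimensional subspace of $J$. Let $q\geq1$ be given, and choose
$l\geq q$ with
\begin{equation}
2nt^l\dim V<(\gamma-1-h)\,t^{q-1}.
\label{eqChoice}
\end{equation}
Let $L\geq\max(l,\dim V)$ be so large that the elements (\ref{eqDefect}) act
as zero on $M_L/M_L^l$. Take any $m\in M_L/M_L^l$, and let
$\phi:\bar V\to M_L/M_L^l$ be the $\bar k$-linear extension of
$v\mapsto m\sigma(v)$. Then
\begin{equation}
\sum_i\phi(v_i)u_i=\phi\Big(\sum_iv_iu_i\Big)\qquad
\mbox{for all }(v_i)\in E_d(\bar V).
\label{eqPhi}
\end{equation}
Put $W=\phi(\bar V)$ and $V^j=\phi^{-1}(W^j)$. By (\ref{eqPhi}), $\phi$
induces a map $E_d(\bar V)\to E_d(W)/E_d(W^j)$ whose kernel is $E_d(V^j)$.
Hence, by (\ref{eqStable}) for $\bar V$,
\[
e(W)-e(W^j)\geq e(\bar V)-e(V^j)\geq\gamma\dim\bar V/V^j=\gamma\dim W/W^j .
\]
So the numbers $\Delta_j=g(W)-g(W^j)$ satisfy
$\Delta_j\geq(\gamma-1-h)\dim W/W^j\geq0$. Summation by parts gives
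\[
S(W)=\sum_{j=1}^{l-1}(t^{j-1}-t^j)\Delta_j+t^{l-1}\Delta_l .
\]
If $W\neq W^q$ then $\Delta_j\geq\gamma-1-h$ for $q\leq j\leq l$, and so
$S(W)\geq(\gamma-1-h)t^{q-1}$. This is impossible by (\ref{eqGeneric}) and
(\ref{eqChoice}). Thus $W=W^q$.

Since $m$ was arbitrary, $M_L\,\sigma(V)\subseteq M_L^q$ for all large $L$.
Since $q$ was arbitrary, $\sigma(V)\subseteq J$. This contradicts $V\neq0$.
\end{proof}

When all $d_i=1$ this is (\ref{eqLinear}). If $\Lambda$ is finite-dimensional
we may take $V=\Lambda/J$, which has no boundary, and we recover the classical
inequality $\chi(t)\geq0$.

\section{The Euler Characteristic}
In this section $G$ is a group generated by $x_1,\ldots,x_n$ for which
$x_i\mapsto1+u_i$ extends to a homomorphism from $G$ to the group of units of
$\Lambda$. For a group given by a presentation $\langle X\mid R\rangle$ this
holds with $\RR=\{r-1\mid r\in R\}$.

\begin{theorem}
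Let $G$ be as above and let $A$ be a finite subset of $G$.
\begin{description}
\item[(i)] $\sum_dt^d\,|AX_d\setminus A|\geq-\chi(t)\,|A|$. In particular, $G$
is non-amenable if $\chi(t)<0$, and $\hat\Xi(\GA)\leq\chi(t)/t$ if $G$ is
infinite.
\item[(ii)] If all $d_i=1$, then every finite generating set $Y$ of $G$
satisfies
\[
|AY\setminus A|\geq-\frac{\chi(t)}{t}\,|A| .
\]
\end{description}
\label{thGroup}
\end{theorem}
\begin{proof}
{\bf (i)} By Theorem~\ref{thAlg}, $\Lambda/J$ is a non-zero $(1+h)$-sparse
representation of $G$. Apply Theorem~\ref{thTransfer} with $H=1$. The
remaining claims follow from F{\o}lner's criterion and (\ref{eqXi}), because
$\sum_dt^d|AX_d\setminus A|\leq t\sum_i|Ax_i\setminus A|$.

{\bf (ii)} By (i) it suffices to present $\Lambda$ on generators $v_y$ of
degree $1$, mapped to $y-1$ for $y\in Y$, without increasing $\chi(t)$. For
each $y$ choose a word $w_y$ in the $x_i$ representing it, and adjoin the
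generator $v_y$ and the relation $v_y-(w_y-1)$. This leaves $\chi(t)$
unchanged.

We now remove the $u_i$ one at a time. Since $x_i$ is a word in $Y$, the ideal
of relations contains an element whose linear part involves $u_i$. The linear
parts of the elements of this ideal are spanned by those of the defining
relations. So some defining relation $\rho$ has a linear part which involves
$u_i$. Solve $\rho=0$ for $u_i$, as a power series without constant term in the
other generators, and substitute it in the other relations. This removes one
generator and one relation of degree $1$, and it lowers the degree of no
relation.
\end{proof}

\begin{corollary}
Let $\GA$ be any presentation, with finitely many generators, of an infinite
group $G$, and suppose that $b_2=\dim H_2(G;k)$ is finite. Then
$\hat\Xi(\GA)\leq2\sqrt{b_2}-b_1$ if $b_2\geq1$, and
$\hat\Xi(\GA)\leq1-b_1$ if $b_2=0$.
\label{crBetti}
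\end{corollary}
\begin{proof}
We choose the relations by the method of Stallings \cite{Sta}. Let all
$d_i=1$, and write $G=F/K$ with $F$ free of rank $n$. There is an exact
sequence
\[
0\to H_2(G;k)\to(K/[K,F])\otimes k\to k^n\to H_1(G;k)\to0 .
\]
Choose $n-b_1+b_2$ elements $r_j\in K$ giving a basis of
$(K/[K,F])\otimes k$. Let $I$ be the closed ideal of $P$ generated by all
$r-1$, $r\in K$, and let $I'$ be the closed ideal generated by the $r_j-1$.
Working modulo any $P^l$, the map $r\mapsto r-1$ induces a homomorphism
$K/[K,F]\to I/(IP^1+P^1I)$ whose image spans the target. So
$I=I'+IP^1+P^1I$ modulo $P^l$, and iteration gives $I=I'$ modulo $P^l$. Both
ideals are closed, hence $I=I'$.

The linear parts of the $r_j-1$ span a space of dimension $n-b_1$. After an
invertible linear change, $n-b_1$ of these series have degree $1$ and the other
$b_2$ have degree at least $2$. With this family as $\RR$ we have
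$\chi(t)\leq1-b_1t+b_2t^2$. By Theorem~\ref{thGroup},
$\hat\Xi(\GA)\leq t^{-1}-b_1+b_2t$, and we take the infimum over $0<t<1$.
\end{proof}

\begin{example}
{\em
Let $F_m$ be free of rank $m\geq1$. For the standard presentation of
${\mathbb Z}^2*F_m$ we have $b_1=m+2$, $b_2=1$ and $\hat\Xi=-m$ (see
\cite[Section~5]{Ros}), so equality holds in Corollary~\ref{crBetti}. Next let
$k={\mathbb F}_p$ and $G=G_1*F_m$, where $G_1$ is a finite $p$-group whose
minimal pro-$p$ presentation has $d$ generators and $r$ relations. Then
$b_1=d+m$ and $b_2=r$, and the set $A=G_1$ shows that
$\hat\Xi(\GA)\geq d-b_1$. Wisliceny \cite{Wis} constructed finite $p$-groups
with $r/d^2\to1/4$. So the coefficient of $\sqrt{b_2}$ cannot be lowered.

For an infinite fundamental group of a closed orientable $3$-manifold,
Poincar\'e duality gives $b_2\leq b_1$. Every presentation of such a group
therefore has $\hat\Xi\leq2\sqrt{b_1}-b_1$, although the Euler characteristic
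of the manifold is $0$.
}
\end{example}

The same constant is valid for the coset graphs of subgroups with few
generators.

\begin{corollary}
Let $H$ be a subgroup of $G$ generated by $m<1/t$ elements. Then the first
inequality of Theorem~\ref{thGroup}~(i) holds for every finite set $A$ of
right cosets of $H$.
\label{crCosets}
\end{corollary}
\begin{proof}
Let $1+f_1,\ldots,1+f_m\in1+P^1$ represent the generators of $H$. Add to $\RR$
all products of $l$ of the $f_j$. This increases $h$ by at most $(mt)^l$. In
the non-zero module which Theorem~\ref{thAlg} provides for the enlarged
family, the $f_j$ generate a nilpotent algebra of operators, so they
annihilate a common non-zero vector. Apply Theorem~\ref{thTransfer} and let
$l\to\infty$.
\end{proof}

\section{Nil Algebras and Torsion Groups}
From now on all $d_i=1$. We recall Golod's relations \cite{Go1,Go2}, with the
proof, since we need to know their total weight.

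\begin{lemma}
Let $r\geq1$, $t<1/r$ and $\eta>0$. There is a family $\RR$ of homogeneous
polynomials, with $h<\eta$, such that any $r$ polynomials in the $u_i$ without
constant term generate a nilpotent subalgebra of $\Lambda$.
\label{lmGolod}
\end{lemma}
\begin{proof}
For $m\geq1$ let $f_1,\ldots,f_r$ be polynomials of degree at most $m$, without
constant term, whose coefficients are distinct commuting indeterminates, say
$q$ in all. Expand each of the $r^l$ products of $l$ of the $f_j$ in these
indeterminates. Each expansion has at most $(l+1)^q$ terms, and their
coefficients are homogeneous polynomials in the $u_i$ of degree at least $l$.
Put all these coefficients in $\RR$. They contribute at most $(l+1)^q(rt)^l$
to $h$, which is less than $2^{-m}\eta$ for a suitable $l=l(m)$.
\end{proof}

Let $1\leq r<n$ and $0<\epsilon<1$. By Lemma~\ref{lmGolod} we can choose
$t<1/r$, and then $\RR$, so that $(1+h)/t<r+\epsilon$. This means that
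\begin{equation}
-\chi(t)/t>n-r-\epsilon>0 .
\label{eqGolod}
\end{equation}

\begin{theorem}
With these choices, and over any field $k$, the following hold.
\begin{description}
\item[(i)] Let $G$ be the group generated by the elements $x_i=1+u_i$ of
$\Lambda$. All its $r$-generated subgroups are nilpotent, and they are finite
$p$-groups if $k$ has characteristic $p$. On these generators,
\[
r-n\leq\hat\Xi(\GA)<r-n+\epsilon .
\]
\item[(ii)] Let $B$ be the non-unital subalgebra of $\Lambda/J$ generated by
the $u_i$. All its $r$-generated subalgebras are nilpotent, so $B$ is nil.
Every finite-dimensional subspace $V$ of $k\oplus B$ satisfies
\begin{equation}
\dim(V+Vu_1+\cdots+Vu_n)\geq(n-r+1-\epsilon)\dim V .
\label{eqExpand}
\end{equation}
\item[(iii)] Let $\mathfrak g$ be the Lie subalgebra of $\Lambda$ generated by
the $u_i$. All its $r$-generated subalgebras are nilpotent, and every
finite-dimensional subspace of the enveloping algebra $U({\mathfrak g})$
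satisfies {\em (\ref{eqExpand})}.
\end{description}
\label{thNil}
\end{theorem}
\begin{proof}
The $u_i$ are nilpotent, so every element of $G$ is a polynomial in them with
constant term $1$. All the statements on nilpotency and finiteness now follow
from Lemma~\ref{lmGolod}.

{\bf (i)} Theorem~\ref{thGroup} and (\ref{eqGolod}) show that $G$ is infinite
and give the upper bound. For the lower bound, use in (\ref{eqXi}) the
F{\o}lner sets of the nilpotent subgroup generated by $x_1,\ldots,x_r$.

{\bf (ii)} This is Theorem~\ref{thAlg} together with (\ref{eqGolod}).

{\bf (iii)} Since $\RR$ is homogeneous, $\mathfrak g$ and
$U=U({\mathfrak g})$ are graded. Let $U^l$ be the sum of the components of $U$
of degree at least $l$. The $\mathfrak g$-module $U/U^l$ has a finite
filtration with trivial one-dimensional factors. So the tensor product
$(\Lambda/J)\otimes(U/U^l)$ has a finite filtration with factors $\Lambda/J$,
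and it is $(1+h)$-sparse by Lemma~\ref{lmHom}. Consider the homomorphism
\[
\pi:U\to(\Lambda/J)\otimes(U/U^l),\qquad f\mapsto(1\otimes1)f .
\]
The algebra $\Lambda$ is local, so the constant term defines a homomorphism
$\varepsilon$ from $\Lambda/J$ onto the trivial module. The composite
$(\varepsilon\otimes{\rm id})\circ\pi$ is the quotient map $U\to U/U^l$. Hence,
for large $l$, $\pi$ is injective on a given finite-dimensional subspace $V$.
By Lemma~\ref{lmHom}, $e(V)\leq e(\pi V)\leq(1+h)\dim V$.
\end{proof}

Part (i) shows that (\ref{eqMain}) is asymptotically attained as $t$ increases
to $1/r$ and $h$ tends to $0$. We do not know whether it is optimal for small
$h$ when $1/t$ is not an integer. Bell and Greenfeld \cite{BG} proved that a
non-amenable monomial algebra contains a non-commutative free subalgebra. By
(ii), a general non-amenable algebra need not even contain a transcendental
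element. For $r\geq2$, part (iii) gives a Lie algebra with a non-amenable
enveloping algebra and no free subalgebra of rank $2$.

\section{Direct Products}
The Tarski number $\TT(G)$ of a non-amenable group is the least number of
pieces in a paradoxical decomposition. By Hall's theorem (see
\cite[Lemma~2.5 and Theorem~2.6]{EGS}) it is the least value of $|S_1|+|S_2|$
over finite sets $S_1,S_2\subseteq G$ such that
\begin{equation}
|A_1S_1\cup A_2S_2|\geq|A_1|+|A_2|\qquad
\mbox{for all finite } A_1,A_2\subseteq G .
\label{eqHall}
\end{equation}
The Tarski number of a group is at most that of any non-amenable subgroup, so
$\TT(G_1\times G_2)\leq\min(\TT(G_1),\TT(G_2))$. In the remarks following
Theorem~1 of \cite{EGS} it is left open whether this inequality can be strict.

\begin{theorem}
For every $r\geq2$ there are finitely generated non-amenable groups $G_1,G_2$
with
\[
\TT(G_1\times G_2)\leq2r+2,\qquad \TT(G_1)\geq2r+4,\qquad \TT(G_2)\geq2r+4 .
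\]
\label{thProduct}
\end{theorem}
\begin{proof}
By \cite[Theorem~2]{EGS}, the Tarski numbers of $2$-generated non-amenable
groups are unbounded. Take such a group $G_2$ with $\TT(G_2)\geq2r+4$, and
write its generators, with repetitions, as $c_1,\ldots,c_r$. There is
$\delta>0$ such that
\begin{equation}
|A\{1,c_1,\ldots,c_r\}|\geq(1+\delta)|A|\qquad
\mbox{for all finite } A\subseteq G_2 .
\label{eqDelta}
\end{equation}
Let $G_1$ be the group of Theorem~\ref{thNil}~(i) with $k={\mathbb F}_p$,
$n=2r$ and $\epsilon=\delta/(r+1)^2$.

The bound $\TT(G_1)\geq2r+4$ comes from the following argument of
\cite[Section~4]{EGS}. In (\ref{eqHall}) we may assume that
$1\in S_1\cap S_2$. If $|S_1|\leq r+1$ then $S_1$ generates a finite subgroup
$H$, and the sets $A_1=S_2H$, $A_2=\{1\}$ violate (\ref{eqHall}). The same
applies to $S_2$.

In $G_1\times G_2$ put
\[
S_1=\{1\}\cup\{(x_i,c_i)\mid 1\leq i\leq r\},\qquad
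S_2=\{1\}\cup\{(x_{r+i},c_i)\mid 1\leq i\leq r\},
\]
and let $\Gamma$ be the subgroup which they generate. We verify (\ref{eqHall})
in $\Gamma$. For a finite set $A\subseteq\Gamma$ and $m\geq1$, let $A^{(m)}$
be the set of elements of $G_2$ with at least $m$ preimages in $A$. Then
$(AS_j)^{(m)}$ contains $A^{(m)}\{1,c_1,\ldots,c_r\}$. Summing
(\ref{eqDelta}) over $m$ gives
\begin{equation}
|AS_j|\geq(1+\delta)|A|,\qquad j=1,2 .
\label{eqLift}
\end{equation}

Suppose that the set $D=A_1S_1\cup A_2S_2$ has fewer than $a=|A_1|+|A_2|$
elements. Fix $s_1\in S_1$ and $s_2\in S_2$, and put
\[
Y_j=s_j^{-1}S_j\setminus\{1\},\qquad A=A_1s_1\cup A_2s_2,\qquad
c=|A_1s_1\cap A_2s_2|=a-|A| .
\]
Theorem~\ref{thGroup} applies to $\Gamma$ through its projection to $G_1$, and
$Y=Y_1\cup Y_2$ generates $\Gamma$. By part (ii) of that theorem and
(\ref{eqGolod}), $|A\cup AY|\geq(r+1-\epsilon)|A|$. Every element of
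$A\cup AY$ outside $D$ lies in one of the two sets
$(A\setminus A_js_j)Y_j$. Therefore
\[
|D|\geq(r+1-\epsilon)|A|-r(2|A|-a)=(1-\epsilon)a+(r-1+\epsilon)c .
\]
Since $|D|<a$ and $r\geq2$, we get $c\leq\epsilon a$. Summing over $s_1$ and
$s_2$ gives $|A_1S_1\cap A_2S_2|\leq(r+1)^2\epsilon a=\delta a$. Together with
(\ref{eqLift}) this yields $|D|\geq(1+\delta)a-\delta a=a$, a contradiction.
Hence $\TT(G_1\times G_2)\leq\TT(\Gamma)\leq2r+2$.
\end{proof}

\end{document}
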